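\documentclass[11pt]{article}
\usepackage[margin=0.75in]{geometry}
\usepackage{amssymb,amsmath,amsthm,enumitem}
\setlist[enumerate,1]{label={(\roman*)},itemsep=1pt,topsep=3pt}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\mc}{\mathcal}
\newcommand{\dec}{\delta_{K_q^r}}
\newcommand{\dfr}{\delta^*_{K_q^r}}
\newcommand{\dint}{\delta^{\Z}_{K_q^r}}

\title{Space and Divisibility in the Hypergraph Nash-Williams Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The decomposition threshold $\dec$ is the minimum codegree density that forces a large $K_q^r$-divisible $r$-graph to have a $K_q^r$-decomposition. For graphs it equals its fractional relaxation $\dfr$, by a 2019 theorem of Glock, K\"uhn, Lo, Montgomery and Osthus. For hypergraphs, Henderson and Postle recently proved that $\dec\le\max\{\dfr,1-c_r/\binom q{r-1}\}$, leaving open whether a second term is needed.

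We show that a second term is needed, and we identify it. For all $q>r\ge2$ we prove that
\[\dec=\max\{\dfr,\ \dint\},\]
where $\dint$ is the threshold for weighting the cliques of the host by integers so that every edge receives weight one. We then prove that $\dec>\dfr$ whenever $r$ is large and $r<q\le(1+c)r$; in this range $1-\dfr$ exceeds $1-\dec$ by a factor exponential in $r$. For simplices of large uniformity we obtain $2^{1-r}/r\le 1-\delta_{K_{r+1}^r}\le2^{-r}$. For fixed $r$ and large $q$, on the other hand, $\dec$ lies between the fractional thresholds for cliques on $q$ and on $q+O_r(\log q)$ vertices. The proofs rest on a construction of absorbers from a lattice condition alone, a parity obstruction that generalizes Graham's graph, and an $\ell^1$ inequality for inclusion matrices.
\end{abstract}

\section{Introduction}

A \emph{$K_q^r$-decomposition} of an $r$-uniform hypergraph (\emph{$r$-graph}) $G$ is a partition of its edges into copies of the complete $r$-graph on $q$ vertices. When $G$ is complete, such a partition is a Steiner system, an object whose study goes back to Kirkman in 1847. A decomposition can exist only if $G$ is \emph{$K_q^r$-divisible}, meaning that $\binom{q-|S|}{r-|S|}$ divides the number of edges containing $S$ whenever $|S|<r$. In 2014, Keevash~\cite{K14} proved that this condition suffices for large complete hypergraphs. Further proofs were found by Glock, K\"uhn, Lo and Osthus~\cite{GKLO}, by Delcourt and Postle~\cite{DP}, and by Keevash~\cite{K24}.

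Extremal design theory asks how far from complete $G$ may be. Write $\delta(G)$ for the least number of edges containing a set of $r-1$ vertices. The \emph{decomposition threshold} $\dec$ is the infimum of all $\theta$ such that every sufficiently large $K_q^r$-divisible $r$-graph with $\delta(G)\ge\theta\cdot v(G)$ has a $K_q^r$-decomposition. A \emph{fractional decomposition} assigns non-negative real weights to the copies of $K_q^r$ in $G$ so that each edge has total weight one. The \emph{fractional threshold} $\dfr$ is defined in the same way as $\dec$ but, as in~\cite{HP}, with no divisibility assumption on $G$.

\subsection{History of Nash-Williams' Conjecture}

In 1970, Nash-Williams~\cite{NW} conjectured that minimum degree $3n/4$ forces a triangle decomposition of a large divisible graph, and Graham observed that $3/4$ would be best possible. Barber, K\"uhn, Lo and Osthus~\cite{BKLO} reduced the asymptotic form of the conjecture to its fractional relaxation, and Delcourt and Postle~\cite{DPNW} proved the conjecture in 2026. For larger cliques the threshold is unknown, and the value that was long expected is wrong~\cite{DHLP}. Nevertheless, Glock, K\"uhn, Lo, Montgomery and Osthus~\cite{GKLMO} proved that $\delta_{K_q^2}=\delta^*_{K_q^2}$ for every $q$. For graphs, then, the problem is one of linear programming.

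\subsection{The Hypergraph Problem}

Glock, K\"uhn and Osthus~\cite{GKO} conjectured that $\dec=1-\Theta_r(q^{1-r})$. The bound $1-\dec\ge r!/(3\cdot14^rq^{2r})$ was proved in~\cite{GKLO}. Delcourt, Lesgourgues and Postle~\cite{DLP} showed that $1-\dfr\ge q^{1-r-o(1)}$ for fixed $r$, and the following theorem transfers their bound to $\dec$.

\begin{thm}[Henderson and Postle~\cite{HP}]\label{thm:HP}
For all $q>r\ge3$ we have $\dec\le\max\{\dfr,\,1-c_r/\binom q{r-1}\}$, where $1/c_r=2^{2r+2}3^rr^{r+1}$.
\end{thm}

The second term is the codegree at which their absorbers can be embedded. It was not known whether it reflects a real obstruction, that is, whether the equality $\dec=\dfr$ extends to hypergraphs. To answer this we use a second relaxation.

\begin{definition}[Integral Threshold]
An \emph{integral decomposition} of $G$ assigns integers, of either sign, to the copies of $K_q^r$ \emph{contained in $G$} so that each edge has total weight one. The \emph{integral threshold} $\dint$ is the infimum of all $\theta$ such that every sufficiently large $K_q^r$-divisible $r$-graph with $\delta(G)\ge\theta\cdot v(G)$ has an integral decomposition.
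\end{definition}

The fractional threshold detects space barriers and the integral threshold detects divisibility barriers. Our first main result is that there are no other barriers.

\begin{thm}\label{thm:main}
For all integers $q>r\ge2$, we have $\dec=\max\{\dfr,\,\dint\}$.
\end{thm}

This is the analogue for designs of Lang's theorem on tilings~\cite{Lang}, which built on the matching theory of Keevash and Mycroft~\cite{KM}. We deduce it from a criterion with no degree condition, Theorem~\ref{thm:general}, of the kind asked about in~\cite[Section~8]{HP}. Our second main result is that the integral term cannot be removed.

\begin{thm}\label{thm:sep}
There is a real $c>0$ such that for all sufficiently large $r$ and all $r<q\le(1+c)r$,
\[\dfr\le1-2^{-(1-c)r}<1-2^{-r}\le\dec .\]
\end{thm}

A gap of this type was found very recently in a different problem, that of finding a Steiner triple system inside a $3$-graph of large codegree. There Lee's parity barrier~\cite{Lee} lies above the fractional threshold~\cite{DLP26}; see also Zheng~\cite{Zheng}. In that problem the triangles are forbidden directly, while the graph to be decomposed is complete.

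Our third result estimates the integral threshold. Let $D(q,r)$ be the coefficient of $t^{r-1}$ in $(1+2t)^r(1+t)^{q-r-1}$. Thus $D(q,2)=q+1$, $D(r+1,r)=r2^{r-1}$, and $2^r\le D(q,r)\le\binom{q+r-1}{r-1}$.

\begin{thm}\label{thm:int}
Let $q>r\ge2$ be integers.
\begin{enumerate}
\item We have $\dint>1-2^{1-r}$. If $q<2r$, then $\dint\ge1-2^{-r}$.
\item We have $\dint\le1-1/D(q,r)$.
\item There is $C=C(r)$ such that, if $q$ is large in terms of $r$ and $q'=q+\lceil C\log q\rceil$, then $\dint\le\delta^*_{K_{q'}^r}$.
\end{enumerate}
\end{thm}

Since $\dfr$ is non-decreasing in $q$, the three theorems combine as follows.

\begin{cor}\label{cor:main}\leavevmode
\begin{enumerate}
\item For all $q>r\ge2$, we have $\dec\le\max\{\dfr,\,1-1/\binom{q+r-1}{r-1}\}$.
\item For all sufficiently large $r$, we have $1-2^{-r}\le\delta_{K_{r+1}^r}\le1-2^{1-r}/r$.
\item For fixed $r$ and large $q$, we have $\dfr\le\dec\le\delta^*_{K_{q'}^r}$, where $q'=q+O_r(\log q)$.
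\end{enumerate}
\end{cor}

Part (i) replaces the constant $c_r$ of Theorem~\ref{thm:HP} by one that tends to $1$ as $q\to\infty$, and for $r=2$ it is exactly the bound of~\cite{GKLMO} for cliques. In part (ii), the lower bound on $1-\delta_{K_{r+1}^r}$ given by~\cite{GKLO} is $r^{-(1+o(1))r}$. By part (iii), any asymptotic formula $(A+o(1))q^{-\alpha}\log^\beta q$ for $1-\dfr$ holds for $1-\dec$ as well, with the same constant $A$.

\subsection{On the Novelty of Our Proof}

The absorbers in~\cite{HP} are built in the complete hypergraph and then embedded in $G$, which costs codegree. We build ours inside $G$, knowing only that most small induced subgraphs of $G$ have the largest possible clique lattice. This property survives the cloning of vertices, and in a large blow-up any signed solution can be converted into an absorber. We take from~\cite{HP} the overall plan of refined absorption, the treatment of one link at a time, and the use of supersaturation for partite gadgets. Our local moves are versions of the boosters and hinges of Delcourt, Kelly and Postle~\cite{DKP} and of Keevash's clique exchanges~\cite{K24}. The idea of extracting absorbers from the definition of a threshold appears for graphs in~\cite{GKLMO}.

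The parity obstruction comes from labelling the vertices by $\F_2^r$ and deleting the $r$-sets with a prescribed sum. For $r=2$ this is Graham's graph. It was suggested by Wild's exponentially small upper bound on the coboundary expansion of complete multipartite complexes~\cite{Wild}.

To separate the thresholds we must find fractional decompositions below codegree density $1-2^{-r}$. The inclusion--exclusion formula that inverts the inclusion matrix loses a factor of at least about $2^r$, which is just too much. We beat it by an exponential factor with a non-linear argument.

\subsection{Notation and Definitions}

Throughout, $q>r\ge2$ and $m:=q!$. A \emph{clique} of $G$ is a $q$-set all of whose $r$-subsets are edges, and $\Delta(G)$ is the maximum $(r-1)$-degree. A \emph{vector} is a finitely supported integer function on $r$-sets, and we identify $r$-graphs and single $r$-sets with their indicator vectors. A vector $L$ is \emph{divisible} if $\binom{q-|S|}{r-|S|}$ divides $\sum_{e\supseteq S}L(e)$ whenever $|S|\le r$. We write $L\equiv L'$ if $L-L'$ is divisible; note that $mL\equiv0$ for every $L$. For a $q$-set $Q$, let $\partial Q$ be the sum of its $r$-subsets. Let $\Lambda(G)$ be the lattice generated by $\partial Q$ over the cliques $Q$ of $G$.

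Given $2r$ distinct vertices $x_i,y_i$, the \emph{octahedron} on $e=\{x_1,\dots,x_r\}$ is the vector
\[O(x;y):=\sum_{I\subseteq[r]}(-1)^{|I|}e_I,\qquad e_I:=\{y_i:i\in I\}\cup\{x_i:i\notin I\}.\]
For any $(q-r)$-set $P$ avoiding these vertices, each $r$-set that misses a pair $\{x_i,y_i\}$ cancels in the following sum, so
\begin{equation}\label{eq:oct}
\sum_{I\subseteq[r]}(-1)^{|I|}\partial(P\cup e_I)=O(x;y).
\end{equation}
In particular octahedra are divisible. We call $O(x;y)$ a \emph{$G$-octahedron on $e$} if $e_I\in G$ for all $I\ne\emptyset$. The set $e$ itself need not be an edge.

\section{Proof Overview}

\begin{definition}[Complete Lattice, Flexible]
An $r$-graph $F$ has a \emph{complete lattice} if every divisible vector supported on $F$ lies in $\Lambda(F)$. It is \emph{flexible} if, in addition, for every $r$-set $e\subseteq V(F)$ and every vertex $v\notin e$ there is an $F$-octahedron on $e$ that avoids $v$.
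\end{definition}

The upper bound in Theorem~\ref{thm:main} follows from the next criterion. A criterion that assumes the existence of many boosters and hinges is stated in~\cite[Section~8]{HP}, where an extension by Delcourt and Postle is announced. Ours needs no such assumption.

\begin{thm}[Space and Divisibility]\label{thm:general}
There is $\mu=\mu(q,r)>0$ such that the following holds for every integer $s\ge q+r$, every $\gamma>0$ and all large enough $n$. Let $G$ be a divisible $r$-graph on $n$ vertices such that
\begin{enumerate}
\item[\textup{(D)}] for every set $S$ of at most $r$ vertices, $G[S\cup Y]$ is flexible for all but a $\mu$ fraction of the $s$-sets $Y\subseteq V(G)\setminus S$; and
\item[\textup{(S)}] every $G'\subseteq G$ with $\Delta(G\setminus G')\le\gamma n$ has a fractional decomposition with all weights at most $n^{r-q}/\gamma$.
\end{enumerate}
Then $G$ has a $K_q^r$-decomposition.
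\end{thm}

To verify (D) above the integral threshold we prove the following.

\begin{prop}\label{prop:flex}
For every $\eps>0$, every sufficiently large $r$-graph $F$ with $\delta(F)\ge(\dint+\eps)v(F)$ is flexible.
\end{prop}

The fractional bound in Theorem~\ref{thm:sep} comes from an inequality for inclusion matrices. For a real function $f$ on $r$-sets and a $q$-set $Q$, put $Uf(Q):=\sum_{e\subseteq Q}f(e)$.

\begin{thm}[$\ell^1$ Inequality]\label{thm:l1}
Let $r\ge2^{23}$, $k:=2\lfloor2^{-23}r\rfloor$, $q=r+a$ with $1\le a\le r-k$, and $N:=q+r+k$. Then every $f:\binom{[N]}r\to\mathbb R$ satisfies $\|f\|_1\le2^{r+2+a/2-k/2}\,\|Uf\|_1$.
\end{thm}

\subsection{Tools}

We use the following results as black boxes.

\begin{thm}[Graver and Jurkat~\cite{GJ}; Wilson~\cite{W73}]\label{thm:GJW}
For all $q>r\ge1$ and $n\ge q+r$, the $r$-graph $K_n^r$ has a complete lattice.
\end{thm}

\begin{thm}[Refined Omni-Absorber; Delcourt and Postle~\cite{DP}]\label{thm:omni}
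There is $C=C(q,r)$ such that for every $X\subseteq K_n^r$ with $\Delta(X)\le n/C$ there are $A_0\subseteq K_n^r\setminus X$ and a family $\mc F$ of cliques of $X\cup A_0$ with the following properties. We have $\Delta(A_0)\le C\max\{\Delta(X),n^{1-1/r}\log n\}$; each edge lies in at most $C$ members of $\mc F$; and for every divisible $L\subseteq X$, some subfamily of $\mc F$ decomposes $L\cup A_0$.
\end{thm}

\begin{thm}[{Henderson and Postle~\cite[Theorem~2.6]{HP}}]\label{thm:low}
For every $\eps>0$ there is $C=C(q,r,\eps)$ such that, for large $n$, every $n$-vertex $r$-graph $G$ with $\delta(G)\ge(\dfr+\eps)n$ has a fractional decomposition with all weights at most $Cn^{r-q}$.
\end{thm}

\begin{thm}[Ehard, Glock and Joos~\cite{EGJ}]\label{thm:EGJ}
For every $h\ge2$ there is $\beta>0$ such that the following holds for large $\Delta$. Let $\mc H$ be an $h$-graph with at most $\exp(\Delta^{\beta})$ edges, in which each vertex lies in at most $\Delta$ edges and each pair in at most $\Delta^{1/2}$. Given at most $\exp(\Delta^{\beta})$ sets $\mc E\subseteq E(\mc H)$, each of size at least $\Delta^{3/2}$, some matching of $\mc H$ contains $(1\pm\Delta^{-\beta})|\mc E|/\Delta$ edges of each $\mc E$.
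\end{thm}

\subsection{Outline of Remainder of Paper}

Section~\ref{sec:embed} collects embedding lemmas. Section~\ref{sec:int} proves Theorem~\ref{thm:int} and Proposition~\ref{prop:flex}. Section~\ref{sec:abs} constructs the absorbers. Section~\ref{sec:frac} proves Theorems~\ref{thm:l1} and~\ref{thm:sep}, and Section~\ref{sec:finish} proves Theorems~\ref{thm:general} and~\ref{thm:main}.

\section{Embedding Gadgets}\label{sec:embed}

In this section all hosts have $n$ vertices, and $n$ is large in terms of all other parameters.

Let $L$ be a non-empty $r$-graph with no isolated vertices. An \emph{$L$-gadget} is an $r$-graph $W$ with $V(W)\supseteq V(L)$ in which every edge meets $V(L)$ in a proper subset of an edge of $L$. It is \emph{$\gamma$-abundant} in $G$ if it has at least $\gamma n^{v(W)-v(L)}$ embeddings into $G$ that fix $V(L)$ pointwise. We use three standard facts about a $\gamma$-abundant gadget $W$ with at most $C$ vertices.
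\begin{enumerate}
\item[(A1)] If $\Delta(D)\le2^{-C-1}\gamma n$, then $W$ is $\gamma/2$-abundant in $G\setminus D$. Indeed, every edge of $W$ has a vertex outside $V(L)$, so it is mapped into $D$ by at most $\Delta(D)n^{v(W)-v(L)-1}$ embeddings.
\item[(A2)] For fixed $p>0$, with probability $1-e^{-\Omega(n)}$ the gadget $W$ is $\gamma p^{e(W)}/2$-abundant in a $p$-random subgraph of $G$. This follows from McDiarmid's inequality.
\item[(A3)] Replace each vertex outside $V(L)$ by $t$ clones. The result, and each gadget contained in it, is $\gamma'$-abundant for some $\gamma'=\gamma'(\gamma,C,t)>0$. This is supersaturation~\cite{ES}: by H\"older's inequality, if $\gamma n^w$ tuples of length $w$ are marked, then at least $\gamma^{t^w}n^{wt}$ arrays with $w$ rows and $t$ columns have all their transversals marked.
\end{enumerate}

The next lemma is a simple form of the General Embedding Lemma of~\cite{EMNW}.

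\begin{lem}[Embedding]\label{lem:embed}
For all $C,\gamma,\eps>0$ there is $\eta>0$ such that the following holds. Let $G$ and $J$ be $r$-graphs on the same vertex set with $\Delta(J)\le\eta n$. Let $L_1,L_2,\dots$ be non-empty subgraphs of $J$, with each edge of $J$ in at most $C$ of them. Let $W_i$ be an $L_i$-gadget with at most $C$ vertices that is $\gamma$-abundant in $G$. Then the $W_i$ have pairwise edge-disjoint embeddings into $G\setminus J$ whose union $D$ satisfies $\Delta(D)\le\eps n$.
\end{lem}

\begin{proof}
We may assume $\eta\le\eps\le2^{-C-2}\gamma$. Embed the gadgets in turn, each uniformly at random subject to avoiding $J$ and the union $D$ of the earlier images, and stop if $\Delta(D)>\eps n$. By (A1), each step has at least $\frac\gamma2n^{v(W_i)-v(L_i)}$ options.

Fix an $(r-1)$-set $T$. The image of $W_i$ can have an edge containing $T$ only if $T_0:=T\cap V(L_i)$ lies in an edge of $L_i$. Whatever the history, this then happens with probability at most $\frac2\gamma(C/n)^{r-1-|T_0|}$. Each $T_0\subseteq T$ arises for at most $C\eta n^{r-|T_0|}$ indices $i$, so these bounds sum to at most $2^rC^r\eta n/\gamma$. For small $\eta$, the Chernoff bound shows that with high probability every $T$ is met in this way at most $\eps n/C$ times. Each image has at most $C$ edges containing $T$, so the process never stops early.
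\end{proof}

We say that $G$ is \emph{$\gamma$-rich} if every $r$-set $e$ has at least $\gamma n^r$ choices of $y$ giving a $G$-octahedron on $e$. If we choose $y_1,\dots,y_r$ in order, each must complete at most $2^{r-1}$ edges. Hence
\begin{equation}\label{eq:rich}
\text{if $\delta(G)\ge(1-2^{1-r}+\eps)n$, then $G$ is $\eps^r$-rich.}
\end{equation}
An \emph{anti-edge} on $e$ is obtained from a complete $r$-partite $r$-graph with parts of size $m$, having $e$ as an edge, by deleting $e$. The complete $r$-partite $r$-graph is divisible, so an anti-edge $A$ on $e$ satisfies $A\equiv-e$. A \emph{fake edge} on $e$ is a union $F$ of $m-1$ anti-edges on $e$ that are disjoint outside $e$, so that $F\equiv e$. These are partite substitutes for the gadgets with the same names in~\cite{DP}. By (A3), in a $\gamma$-rich $r$-graph both are $\gamma'$-abundant on every $r$-set, for some $\gamma'=\gamma'(\gamma,q,r)>0$.

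\begin{lem}[Trimming]\label{lem:trim}
Let $\gamma,\eps>0$ and let $G$ be $\gamma$-rich. For every vector $L$ on $V(G)$ there is $D\subseteq G$ with $D\equiv L$ and $\Delta(D)\le\eps n$.
\end{lem}

\begin{proof}
Let $J$ be a $p$-random subgraph of $K_n^r$, for a small constant $p$. By (A2) we may assume that $\Delta(J)\le2pn$ and that every $r$-set has a $J$-octahedron. Subtracting multiples of octahedra and reducing modulo $m$, we find a vector $M\equiv-L$ supported on $J$ with entries in $\{0,\dots,m-1\}$. Use Lemma~\ref{lem:embed} to embed $M(e)$ anti-edges on each $e\in J$, and let $D$ be their union.
\end{proof}

\section{The Integral Threshold}\label{sec:int}

\subsection{From Subgraphs to Vectors}

\begin{lem}\label{lem:vectors}
Let $\gamma,\eps>0$ and let $n$ be large. Suppose that $G$ is a $\gamma$-rich $r$-graph on $n$ vertices, and that every divisible $G'\subseteq G$ with $\Delta(G\setminus G')\le\eps n$ lies in $\Lambda(G)$. Then $G$ has a complete lattice.
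\end{lem}

\begin{proof}
In this proof, \emph{bounded} means that the $\ell^1$ norm is at most a suitable function of $q$ and $r$.

First let $L\subseteq G$ be a bounded divisible subgraph. Since $G\setminus L$ is $\gamma/2$-rich, Lemma~\ref{lem:trim} gives $D\subseteq G\setminus L$ with $D\equiv G$ and $\Delta(D)\le\eps n/2$. Both $G\setminus D$ and $G\setminus(D\cup L)$ lie in $\Lambda(G)$, and hence so does $L$.

In particular $e+A\in\Lambda(G)$ whenever $e\in G$ and $A\subseteq G$ is an anti-edge on $e$. So, modulo $\Lambda(G)$, we may replace a term $-e$ by an anti-edge on $e$. We may also replace a term $+e$ by the negative of an anti-edge, and then replace each of the resulting terms. If every anti-edge is chosen on unused vertices, this turns any bounded divisible vector supported on $G$ into a bounded divisible subgraph of $G$. All such vectors therefore lie in $\Lambda(G)$.

Finally, define a linear map $\rho$ by $\rho(e):=e$ for $e\in G$ and $\rho(e):=e-O_e$ for $e\notin G$, where $O_e$ is a $G$-octahedron on $e$. If $L$ is divisible and supported on $G$, then Theorem~\ref{thm:GJW} gives $L=\sum_Qc_Q\partial Q$ with integers $c_Q$, where $Q$ ranges over all $q$-sets. Thus $L=\rho(L)=\sum_Qc_Q\rho(\partial Q)$, and each $\rho(\partial Q)$ is bounded, divisible and supported on $G$.
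\end{proof}

\subsection{Divisibility Barriers}

\begin{proof}[Proof of Theorem~\ref{thm:int}(i)]
Suppose that $\theta>1-2^{1-r}$ and that there are arbitrarily large $r$-graphs $G$ with $\delta(G)\ge\theta n-O(1)$ and no complete lattice. By \eqref{eq:rich} and Lemma~\ref{lem:vectors}, they contain divisible subgraphs with minimum codegree at least $(\theta-o(1))n$ and no integral decomposition. Hence $\dint\ge\theta$, and it remains to construct such $r$-graphs.

\emph{Case 1: $q<2r$.} Label the vertices by elements $\sigma(v)\in\F_2^r$, using the labels as equally as possible. For a set $T$ put $\sigma(T):=\sum_{v\in T}\sigma(v)$, with coordinates $\sigma_i(T)$. Let $G$ consist of the $r$-sets $e$ with $\sigma(e)\ne\mathbf 1:=(1,\dots,1)$. Then $\delta(G)\ge(1-2^{-r})n-O(1)$.

Say that an $\F_2$-valued function on sets has \emph{degree at most $j$} if it is a linear combination of the functions $T\mapsto1[S\subseteq T]$ with $|S|\le j$. The function $\pi:=\sigma_1\cdots\sigma_r$ has degree at most $r$, say $\pi(T)=\sum_Sp_S1[S\subseteq T]$, and it is the indicator of $\sigma(T)=\mathbf1$. The number of non-edges in a $q$-set $Q$ is therefore, modulo $2$,
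\[h(Q):=\sum_{e\subseteq Q}\pi(e)=\sum_Sp_S\binom{q-|S|}{r-|S|}1[S\subseteq Q]=\pi(Q)+\pi'(Q),\]
where $\pi'$ has degree at most $r-1$. Since $\sigma_1\pi=\pi$, the function
\[g:=\sigma_1h=\pi+\sigma_1\pi'\]
has degree at most $r$ on $q$-sets. It vanishes on every clique of $G$.

If integers $c_Q$ satisfy $\sum c_Q\partial Q=0$, then summing over the $r$-sets containing $S$ gives $\sum_{Q\supseteq S}c_Q=0$ for all $|S|\le r$. Hence $\sum c_Qg(Q)=0$. It follows that $g(Q_1)=g(Q_2)$ whenever $\partial Q_1-\partial Q_2\in\Lambda(G)$.

Let $e$ be an $r$-set labelled by the $r$ unit vectors. Form $Q_1$ by adding $q-r$ vertices labelled $0$, and form $Q_2$ from $Q_1$ by exchanging one of these for a vertex labelled $\mathbf1$. As $q-r<r$, the only non-edge in either set is $e$. So $\partial Q_1-\partial Q_2$ is divisible and supported on $G$. But $g(Q_1)=1$ and $g(Q_2)=0$, so this vector is not in $\Lambda(G)$.

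\emph{Case 2: $q\ge2r$.} It suffices to find $G$ with an edge $z$ in no clique, since then $mz\notin\Lambda(G)$. For $r=2$ take a balanced complete tripartite graph. For $r\ge3$, let $i:=\lceil r/2\rceil$ and $b:=\binom ri$. Fix an $r$-set $z$ and list its $(r-i)$-subsets as $(z_t:t\in\Z_b)$. Label the other vertices as equally as possible by $\Z_i\times\Z_b$. From $K_n^r$ delete $z_t\cup I$ whenever $I$ is an $i$-set outside $z$ with label sum $(0,t)$. Each $(r-1)$-set loses at most $n/(ib)+O(1)$ edges, and $ib=r\binom{r-1}{i-1}>2^{r-1}$. By the Erd\H os--Ginzburg--Ziv theorem~\cite{EGZ}, any $q-r\ge2i-1$ vertices outside $z$ include $i$ whose first coordinates sum to zero. So $z$ is in no clique.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:flex}]
By Theorem~\ref{thm:int}(i) and \eqref{eq:rich}, $F$ is $\eps^r$-rich, which provides the required octahedra. Every divisible $F'\subseteq F$ with $\Delta(F\setminus F')\le\eps v(F)/2$ has an integral decomposition. Now apply Lemma~\ref{lem:vectors}.
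\end{proof}

\subsection{Upper Bounds}

\begin{lem}\label{lem:criterion}
Let $d<2^{-r}$, let $n$ be large, and let $G$ be an $n$-vertex $r$-graph with $\delta(G)\ge(1-d)n$. Suppose that the following holds for all $0\le j\le r$.
\begin{itemize}
\item[$(*)$] Given $j$ disjoint pairs of vertices, whose transversals are all edges if $j=r$, there is a $(q-j)$-set $P$ avoiding them such that $P\cup T$ is a clique for every transversal $T$.
\end{itemize}
Then $G$ has a complete lattice.
\end{lem}

\begin{proof}
Let $\phi:\Z^G\to\Z^G/\Lambda(G)$ be the quotient map. By \eqref{eq:oct} and $(*)$, it vanishes on every octahedron supported on $G$. We first extend $\phi$ linearly to all vectors so that it vanishes on all octahedra. We will repeatedly use that any $2^r$ sets of size $r-1$ have a common neighbour outside any bounded set.

Call $O(x;y)$ \emph{$j$-clean} if all its transversals that contain some $y_i$ with $i>j$ are edges. Thus the $0$-clean octahedra are the $G$-octahedra, and every octahedron is $r$-clean.

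\emph{Claim.} Two $j$-clean octahedra $O(x;y)$ and $O(x;y')$ with $y_i=y'_i$ for all $i\le j$ differ by a signed sum of octahedra supported on $G$.

For $i=j+1,\dots,r$ in turn, replace both $y_i$ and $y'_i$ by one new vertex $z_i$, chosen so that both octahedra remain $j$-clean. This requires $z_i$ to complete at most $2\cdot2^{r-1}$ edges. Each replacement changes an octahedron by an octahedron with $i$th pair $\{y_i,z_i\}$ or $\{y'_i,z_i\}$, which is supported on $G$. At the end the two octahedra coincide, and the claim follows.

By the case $j=0$, we can define $\phi$ on each non-edge so that $\phi$ vanishes on all $0$-clean octahedra. Suppose that it vanishes on all $(j-1)$-clean octahedra, and let $O(x;y)$ be $j$-clean. Choose a new vertex $z$, and then new vertices $y'_{j+1},\dots,y'_r$, so that every transversal of
\[\{x_1,y_1\},\dots,\{x_{j-1},y_{j-1}\},\ \{x_j,y_j,z\},\ \{x_{j+1},y'_{j+1}\},\dots,\{x_r,y'_r\}\]
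that contains a new vertex is an edge. Each new vertex must complete at most $3\cdot2^{r-2}$ edges. By the claim, replacing $y_i$ by $y'_i$ for all $i>j$ does not change $\phi(O(x;y))$. The resulting octahedron is the difference of two $(j-1)$-clean ones, whose $j$th pairs are $(x_j,z)$ and $(y_j,z)$. So $\phi(O(x;y))=0$. By induction, $\phi$ vanishes on all octahedra.

Now put $g(Q):=\phi(\partial Q)$ for every $q$-set $Q$. Given $j$ disjoint ordered pairs and a $(q-j)$-set $P$ avoiding them, the corresponding \emph{$j$th difference} is $\sum_T\pm g(P\cup T)$, summed over the transversals $T$ with alternating signs. By \eqref{eq:oct}, all $r$th differences vanish. If all $(j+1)$st differences vanish, then a $j$th difference is unchanged when one vertex of $P$ is exchanged for another, so it does not depend on $P$. Choosing $P$ by $(*)$ shows that it is zero, since $g$ vanishes on cliques. Descending to $j=0$ gives $g=0$. By Theorem~\ref{thm:GJW}, $\phi$ vanishes on every divisible vector, as required.
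\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:int}(ii) and (iii)]
A divisible $r$-graph with a complete lattice has an integral decomposition, so we only need to check the hypotheses of Lemma~\ref{lem:criterion}.

For (ii), let $d<1/D(q,r)\le2^{-r}$, and choose $P$ one vertex at a time. The number of edges that each vertex must complete is at most the coefficient of $t^{r-1}$ in $(1+2t)^j(1+t)^{q-j-1}$, which is at most $D(q,r)$.

For (iii), suppose that $\delta(G)\ge(\delta^*_{K_{q'}^r}+\eps)n$. There are arbitrarily large $K_{q'}^r$-free $r$-graphs with minimum codegree density at least $1-d$, where $d=C_0(r)(q')^{1-r}\log q'$; see~\cite{KMV,LZ}, or take Tur\'an graphs if $r=2$. Hence $\delta(G)\ge(1-d)n$, and $d<2^{-r}$ for large $q$. Take a fractional $K_{q'}^r$-decomposition of $G$, and choose a $q'$-clique $K$ with probability proportional to its weight. As $e(G)\ge\frac12\binom nr$, a given $i$-set with $i\le r$ lies in $K$ with probability at most $2\binom{q'}i/\binom ni$.

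Let $R$ be the union of the $j$ pairs in $(*)$. Call a set $T$ \emph{bad} if it is a single vertex of $R$, or if it avoids $R$, has size between $1$ and $r-1$, and forms a non-edge with some subset of $R$. At most $4^r\cdot2d\binom ni$ sets of size $i$ are of the second kind. So the expected number of bad subsets of $K$ is at most
\[4^{r+1}rd\,(q')^{r-1}+o(1)=O_r(\log q').\]
For a suitable $C$ and large $q$, this is at most $q'-q$. Delete a vertex from each bad subset of a suitable $K$, and let $P$ consist of any $q-j$ of the remaining vertices.
\end{proof}

\section{Absorbers from Lattices}\label{sec:abs}

An \emph{absorber} for a divisible $r$-graph $L$ is an $L$-gadget $A$ such that both $A$ and $A\cup L$ have $K_q^r$-decompositions. This section proves the following.

\begin{thm}[Counting Absorbers]\label{thm:abs}
For all $t$ and $s\ge q+r$ there are $C,\gamma>0$ such that the following holds for large $n$. Suppose that $G$ satisfies \textup{(D)} with $\mu\le1/(2^{r+2}t)$. Then every non-empty divisible $L\subseteq G$ with at most $t$ edges has an absorber with at most $C$ vertices that is $\gamma$-abundant in $G$.
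\end{thm}

\subsection{Links and Clones}

For $|S|\le r$, let $L|_S$ be the restriction of a vector $L$ to the $r$-sets containing $S$. Call $L$ \emph{$S$-divisible} if $L=L|_S$ and $L$ satisfies the divisibility condition at every superset of $S$. If $L$ is divisible, then $L|_S$ is $S$-divisible. An $r$-graph $F$ is \emph{link-complete} if, for every $S$, every $S$-divisible vector supported on $F$ is an integer combination of vectors $(\partial Q)|_S$ in which $Q\supseteq S$ is a clique of $F$. To \emph{clone} a vertex $x$ is to add a new vertex $x'$ and the edges $(e\setminus\{x\})\cup\{x'\}$ for all edges $e\ni x$.

\begin{lem}\label{lem:clone}
Every flexible $r$-graph on at least $q+r$ vertices is link-complete. Moreover, cloning a vertex preserves link-completeness.
\end{lem}

\begin{proof}
Let $F$ be flexible, and let $L$ be $S$-divisible and supported on $F$. There is an integer combination $L_1$ of vectors $\partial Q$, over $q$-sets $Q\supseteq S$, with $L_1|_S=L$. This is trivial if $|S|=r$, and otherwise it is Theorem~\ref{thm:GJW} applied in the link of $S$. A non-edge $e$ in the support of $L_1$ does not contain $S$. Eliminate it by subtracting a multiple of an $F$-octahedron on $e$ that avoids a vertex of $S\setminus e$. We obtain a divisible vector $L_2$ supported on $F$ with $L_2|_S=L$. Write $L_2$ as an integer combination of cliques of $F$, and discard those that do not contain $S$.

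Now let $F$ be link-complete, and let $F'$ be obtained by adding a clone $x'$ of $x$. No edge contains both $x$ and $x'$. So if $S$ meets $\{x,x'\}$, or if $|S|=r$, then the edges containing $S$ lie in a copy of $F$, and the condition at $S$ holds. Otherwise, let $L$ be $S$-divisible and supported on $F'$. By the case just treated, we can cancel $L|_{S\cup\{x'\}}$ using cliques that contain $S\cup\{x'\}$. What remains is $S$-divisible and supported on $F$.
\end{proof}

\subsection{From Signed Solutions to Packings}

Let $1\le j<k$, let $Y_1,\dots,Y_s$ be disjoint infinite sets, and let $\mc K$ be a family of $k$-subsets of $[s]$. A \emph{block of type $K\in\mc K$} is a transversal of $(Y_i:i\in K)$. Write $\partial_jB$ for the sum of the $j$-subsets of a block $B$.

\begin{lem}\label{lem:simple}
Let $Z$ be a finite subset of $\bigcup Y_i$. Let $M$ be a $\{0,\pm1\}$-valued function on $j$-sets, supported on subsets of $Z$, that is an integer combination of the $\partial_jB$. Then there are finite families $\mc B^+,\mc B^-$ of blocks such that
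\begin{enumerate}
\item any two blocks of the same family share fewer than $j$ vertices;
\item $\sum_{B\in\mc B^+}\partial_jB-\sum_{B\in\mc B^-}\partial_jB=M$; and
\item if $B\in\mc B^\pm$ and $|B\cap Z|\ge j$, then $|B\cap Z|=j$ and $M(B\cap Z)=\pm1$, respectively.
\end{enumerate}
\end{lem}

\begin{proof}
Write $M$ as the sum of a multiset of signed blocks. Enlarging $Z$ only strengthens (iii), so we may assume that $Z$ contains all these blocks. A \emph{fresh} vertex is one that is outside $Z$ and has not been used before.

\emph{One type.} Suppose first that all blocks have the same type. Take a prime $p\ge k$, and let $\Omega$ be the complete $k$-partite $j$-graph whose parts are copies of $\F_p$, indexed by $k$ distinct points of $\F_p$. Let $\Upsilon_0$ consist of the graphs of the polynomials of degree less than $j$, and $\Upsilon_1$ of the graphs of the monic polynomials of degree $j$. Each family covers every edge of $\Omega$ exactly once, and a member of $\Upsilon_0$ meets a member of $\Upsilon_1$ in at most $j$ vertices. Fix $B_0\in\Upsilon_0$. We always place copies of $\Omega$ with their parts in the corresponding sets $Y_i$.

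First we \emph{split} every signed block $B$. Take a copy of $\Omega$ with $B_0=B$ and all other vertices fresh. Replace $B$ by the blocks of $\Upsilon_1$ with the sign of $B$, and the blocks of $\Upsilon_0\setminus\{B_0\}$ with the opposite sign. The signed sum is still $M$, and now:
\begin{itemize}
\item every block meets $Z$ in at most $j$ vertices;
\item a $j$-set not contained in $Z$ is covered at most once by each sign; and
\item two blocks through a $j$-set $e\subseteq Z$ come from different copies of $\Omega$, so they meet exactly in $e$.
\end{itemize}

Next, for each $j$-set $e\subseteq Z$, pair the positive blocks through $e$ with the negative ones, leaving one block of sign $M(e)$ if $M(e)\ne0$. Each block is in at most one pair. We shall eliminate the pairs.

Given blocks $B,B'$ with $B\cap B'=e$, take a copy of $\Omega$ in which $B_0=B$, the member of $\Upsilon_1$ through $e$ is $B'$, and all other vertices are fresh. Let $E(B,B')$ consist of $\Upsilon_1\setminus\{B'\}$ with positive sign and $\Upsilon_0\setminus\{B\}$ with negative sign. Its signed sum is $\partial_jB-\partial_jB'$. Its positive blocks cover the edges of $\Omega$ not contained in $B'$, and its negative blocks cover those not contained in $B$, once each.

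For a pair $(B^+,B^-)$ at $e$, choose a block $B'\supseteq e$ whose other vertices are fresh, and replace the pair by $E(B^+,B')\cup E(B',B^-)$. The two copies of $\Omega$ share only $B'$, so the new blocks cover every $j$-set at most once with each sign. They do not cover $e$, and they cover every other $j$-subset of $B^\pm$ exactly as $B^\pm$ did. Any further $j$-set that they cover contains a vertex created for this pair. Finally, each of them meets $Z$ in a proper subset of $e$. So once all pairs are eliminated, (i)--(iii) hold.

\emph{Several types.} Write $M=\sum_KM_K$, where $M_K$ is the contribution of the blocks of type $K$. Suppose that $M_K(e)>0>M_{K'}(e)$ for some $j$-set $e\subseteq Z$. Take a $j$-uniform octahedron $O$ on $e$, pairing each vertex with a fresh vertex of the same set $Y_i$. By the $j$-uniform form of \eqref{eq:oct}, $O$ is an integer combination of blocks of type $K$, and also of blocks of type $K'$. Replace $M_K$ by $M_K-O$ and $M_{K'}$ by $M_{K'}+O$. This decreases $\sum_K\sum_{e\subseteq Z}|M_K(e)|$, so the process ends.

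At that point each $M_K$ takes values in $\{0,\pm1\}$. No $j$-set has the same non-zero value in two of them, and for $e\subseteq Z$ any non-zero value $M_K(e)$ equals $M(e)$. Now apply the one-type case to each $M_K$ in turn, with $Z$ replaced by the set consisting of $Z$ and all vertices used so far, and take the unions of the resulting families. Properties (ii) and (iii) follow at once. If two blocks of the same sign and of types $K\neq K'$ shared $j$ vertices, then (iii) for the later type and then for the earlier type would give a $j$-set at which $M_K$ and $M_{K'}$ both have that sign. This proves (i).
\end{proof}

\subsection{Counting Absorbers}

\begin{proof}[Proof of Theorem~\ref{thm:abs}]
Let $R:=V(L)$, and let $\mc S$ be the family of all subsets of edges of $L$, so that $|\mc S|\le2^rt$. By (D), for at least half of the $s$-sets $Y$ outside $R$, the $r$-graph $G[S\cup Y]$ is flexible for every $S\in\mc S$. By the pigeonhole principle, there is an $r$-graph $F_0$ on $R\cup[s]$ that is induced by $\Omega(n^s)$ ordered choices of $Y$ and has $F_0[S\cup[s]]$ flexible for every $S\in\mc S$. Let $F$ be obtained from $F_0$ by replacing each $i\in[s]$ by an infinite set $Y_i$ of clones.

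It suffices to find a finite absorber for $L$ in $F$. Indeed, there are only boundedly many possibilities for $(L,F_0)$ up to isomorphism, so its size is bounded, and then (A3), applied to the edges of $F_0$ that lie in a set $S\cup[s]$ with $S\in\mc S$ and meet $[s]$, shows that it is abundant.

We build families $\mc P^+,\mc P^-$ of cliques of $F$, initially empty. Write $\partial\mc P^\pm$ for the sum of $\partial Q$ over $Q\in\mc P^\pm$, and put
\[M:=L+\partial\mc P^--\partial\mc P^+.\]
This vector is always divisible. We process the sets $S\in\mc S$ in order of non-increasing size, and we maintain two invariants:
\begin{enumerate}
\item[(a)] both $\partial\mc P^+$ and $L+\partial\mc P^-$ take values in $\{0,1\}$;
\item[(b)] if $M(e)\ne0$, then $e\cap R$ is an unprocessed member of $\mc S$.
\end{enumerate}

If $|S|=r$, then $S$ is an edge of $L$. It lies in a clique of $F_0[S\cup[s]]$, because $mS$ is divisible. Add to $\mc P^+$ a copy of this clique whose vertices outside $S$ are unused. Both invariants persist.

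Suppose that $|S|<r$. Put $j:=r-|S|$ and $k:=q-|S|$, and let $\mc K$ be the family of $k$-sets $K\subseteq[s]$ for which $S\cup K$ is a clique of $F_0$. By (b) and the order of processing, every edge in the support of $M|_S$ meets $R$ exactly in $S$. By Lemma~\ref{lem:clone}, every finite blow-up of $F_0[S\cup[s]]$ is link-complete. Hence the function $e\mapsto M(S\cup e)$, on $j$-subsets of $\bigcup Y_i$, is an integer combination of the $\partial_jB$ over blocks $B$. Apply Lemma~\ref{lem:simple} to it, with $Z$ the set of vertices outside $R$ used so far, and add $S\cup B$ to $\mc P^\pm$ for each $B\in\mc B^\pm$.

By Lemma~\ref{lem:simple}(i), two new cliques of the same sign share no edge. By Lemma~\ref{lem:simple}(iii), a new clique of sign $\pm$ contains an $r$-subset $e$ of $R\cup Z$ only if $M(e)$ was $\pm1$. If $M(e)=1$ then $e$ was not in $\partial\mc P^+$, and if $M(e)=-1$ then $e$ was not in $L+\partial\mc P^-$. So (a) persists. By Lemma~\ref{lem:simple}(ii), we now have $M|_S=0$. Every other edge of a new clique meets $R$ in a proper subset of $S$, so (b) persists.

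At the end $M=0$. Let $A:=\partial\mc P^-$. Then $\mc P^-$ decomposes $A$ and $\mc P^+$ decomposes $A\cup L$. Each clique of $\mc P^-$ meets $R$ in a member of $\mc S$ of size less than $r$, so $A$ is an $L$-gadget.
\end{proof}

\section{Fractional Decompositions in Large Uniformity}\label{sec:frac}

\subsection{The $\ell^1$ Inequality}

On a ground set $Y$ with $|Y|\ge q+r$, the eigenvalues of $U^*U$ are the positive integers $\binom{q-i}{r-i}\binom{|Y|-r-i}{q-r}$ for $0\le i\le r$; see~\cite{W82}. Hence
\begin{equation}\label{eq:gap}
\sum_{e\subseteq Y}f(e)^2\le\sum_{Q\subseteq Y}Uf(Q)^2\qquad\text{whenever }|Y|\ge q+r.
\end{equation}
With the Cauchy--Schwarz inequality this gives $\|f\|_1\le2^{N/2}\|Uf\|_1$. To gain a further factor $2^{-k}$, we show that almost all of the $\ell^2$ mass of $f$ lies on an exponentially small fraction of the sets.

\begin{proof}[Proof of Theorem~\ref{thm:l1}]
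Let $g:=Uf$, and normalize so that $\|g\|_1=1$. By \eqref{eq:gap}, $\|f\|_2\le1$. Let $T:=(U^*U)^{-1}U^*$. This operator commutes with permutations of $[N]$, has $\ell^2$ operator norm at most $1$, and satisfies $Tg=f$. Let $\mc B$ be the family of $q$-sets $Q$ with $|g(Q)|>4^{-k}$, and let $g'$ be the restriction of $g$ to the remaining $q$-sets. Then $|\mc B|\le4^k$ and $\|g'\|_2\le2^{-k}$.

Fix a set $Z\subseteq[N]$ of size $24k$. Call $e\subseteq[N]$ \emph{balanced} if
\[6k\le|(e\mathbin\triangle Q)\cap Z|\le18k\qquad\text{for every }Q\in\mc B,\]
and let $\Theta$ be the indicator function of the balanced $r$-sets. By Hoeffding's inequality, at most $2^N\cdot4^k\cdot2e^{-3k}\le2^{N+1}4^{-k}$ subsets of $[N]$ are unbalanced.

\emph{Claim.} For every $Q\in\mc B$, the function $\psi:=T1_Q$ satisfies $|\langle f,\Theta\psi\rangle|\le2\cdot4^{-k}$.

Assuming the claim, and expanding $f=Tg'+\sum_{Q\in\mc B}g(Q)T1_Q$, we get
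\[\|\Theta f\|_2^2=\langle\Theta f,f\rangle\le2^{-k}\|\Theta f\|_2+2\cdot4^{-k}.\]
Hence $\|\Theta f\|_2\le2\cdot2^{-k}$. Applying the Cauchy--Schwarz inequality to the balanced and the unbalanced sets separately gives
\[\|f\|_1\le2^{N/2}\cdot2\cdot2^{-k}+(2^{N+1}4^{-k})^{1/2}\le2^{N/2-k+2}=2^{r+2+a/2-k/2}.\]

It remains to prove the claim. We have $\|\psi\|_2\le1$, and $\psi(e)$ depends only on $|e\cap Q|$. Both $Q$ and its complement $Q^c$ have size between $r$ and $2r$. Call an $r$-set $e$ \emph{extreme} if $|P\setminus e|\le r/32$ for some $P\in\{Q,Q^c\}$, and \emph{central} otherwise. We show that each kind contributes at most $4^{-k}$.

\emph{Extreme sets.} Choose $e$ uniformly at random among the $r$-sets with a given value of $|e\cap Q|$ for which $|P\setminus e|\le r/32$. Then also $|e\setminus P|\le r/32$. The sets $P\setminus e$ and $e\setminus P$ are independent uniformly random subsets, of given sizes, of $P$ and $P^c$. So any fixed set of $6k$ vertices lies in $e\mathbin\triangle P$ with probability at most $32^{-6k}$. If $e$ is balanced, then $e\mathbin\triangle P$ contains at least $6k$ vertices of $Z$, and this has probability at most $2^{24k}32^{-6k}=2^{-6k}$. Since $\psi$ is constant on each class under consideration, the restriction of $\Theta\psi$ to the extreme sets has $\ell^2$ norm at most $2^{-3k}$. As $\|f\|_2\le1$, these sets contribute at most $2^{-3k}$.

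\emph{Central sets.} Put $A_1:=Q\setminus Z$ and $A_2:=Q^c\setminus Z$, so that $r/2\le|A_l|\le2r$. Let $\bar f$ and $\bar g$ be the averages of $f$ and $g$ under $\Gamma:=\operatorname{Sym}(A_1)\times\operatorname{Sym}(A_2)$. Then $U\bar f=\bar g$ and $\|\bar g\|_1\le1$. The function $\Theta\psi$ and the family of central sets are both $\Gamma$-invariant. So the contribution of the central sets is unchanged when $f$ is replaced by $\bar f$, and it is enough to show that
\begin{equation}\label{eq:central}
\sum_{e\text{ central}}\bar f(e)^2\le2^{-4k}.
\end{equation}

Obtain $Y$ from $[N]$ by deleting $k/2$ uniformly random vertices from each of $A_1$ and $A_2$. Then $|Y|=q+r$. Any $q$-set $Q'\subseteq Y$ has at least $k$ vertices outside $Z$. So for some $l$ it contains at least $k/2$ vertices of $A_l$, and it also misses at least $k/2$ of them. Its $\Gamma$-orbit therefore has at least $\binom{|A_l|}{k/2}\ge(r/k)^{k/2}\ge2^{11k}$ members, which forces $|\bar g(Q')|\le2^{-11k}$. By \eqref{eq:gap},
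\[\sum_{e\subseteq Y}\bar f(e)^2\le\sum_{Q'\subseteq Y}\bar g(Q')^2\le2^{-11k}.\]
A central set $e$ has $|A_l\setminus e|\ge r/32-24k$ for $l=1,2$. So it lies in $Y$ with probability at least $\big((r/32-25k)/(2r)\big)^k\ge2^{-7k}$. Taking expectations gives \eqref{eq:central}.
\end{proof}

\subsection{Separating the Thresholds}

\begin{proof}[Proof of Theorem~\ref{thm:sep}]
Theorem~\ref{thm:int}(i) gives $\dec\ge\dint\ge1-2^{-r}$. It remains to bound $\dfr$. Use the notation of Theorem~\ref{thm:l1}, put $\lambda:=2^{r+2+3a/2-k/2}$, and let $V$ be a set of $n$ vertices, where $n$ is large. We have $\binom Nq\le2^a\binom Nr$, because $N-r\le2r$. Averaging Theorem~\ref{thm:l1} over the $N$-subsets of $V$ therefore gives
\[\E_e|f(e)|\le\lambda\,\E_Q|Uf(Q)|\qquad\text{for every }f:\tbinom Vr\to\mathbb R,\]
where $e$ and $Q$ are a uniformly random $r$-set and $q$-set.

For a function $w$ on $q$-sets, let $\mc Aw(e)$ be the average of $w$ over the $q$-sets containing $e$, so that $\E[w\cdot Uf]=\binom qr\E[f\cdot\mc Aw]$. Put $\kappa:=\binom qr\lambda$. For any function $h$ on $r$-sets, the functional $Uf\mapsto\binom qr\E[fh]$ has norm at most $\kappa\|h\|_\infty$ on a subspace of $L^1$. By the Hahn--Banach theorem, there is $w$ with
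\begin{equation}\label{eq:solve}
\mc Aw=h\qquad\text{and}\qquad\|w\|_\infty\le\kappa\|h\|_\infty.
\end{equation}

Let $1/d:=4\binom qr^2\lambda$, and let $G$ be an $r$-graph on $V$ with $\delta(G)\ge(1-d)n$. For each edge $e$, the fraction of $q$-sets containing $e$ that are not cliques is at most $\theta:=2d\binom qr$, and $\theta\kappa=1/2$. Let $w_0$ be the indicator function of the cliques. Let $h_0$ equal $1-\mc Aw_0$ on $G$ and $0$ elsewhere, so that $\|h_0\|_\infty\le\theta$. Given $h_i$, solve \eqref{eq:solve} for $h=h_i$, and let $w_{i+1}$ be the restriction of the solution to the cliques. Let $h_{i+1}$ equal $h_i-\mc Aw_{i+1}$ on $G$ and $0$ elsewhere. Then
\[\|h_{i+1}\|_\infty\le\theta\kappa\|h_i\|_\infty=\tfrac12\|h_i\|_\infty,\qquad\text{and so}\qquad\sum_{i\ge1}\|w_i\|_\infty\le2\kappa\theta=1.\]
Thus $w:=\sum_{i\ge0}w_i$ is non-negative, is supported on cliques, and satisfies $\mc Aw=1$ on $G$. After scaling, it is a fractional decomposition. Hence $\dfr\le1-d$.

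Finally, choose $c>0$ with $2c\log_2(e(1+c)/c)+5c/2<2^{-23}$. If $a\le cr$, then $\binom qr\le(e(1+c)/c)^{cr}$. Since $k/2\ge2^{-23}r-1$, we get $1/d\le2^{(1-c)r}$ for all large $r$.
\end{proof}

\section{The Finish}\label{sec:finish}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Let $t:=\binom qrm^{r+1}$ and $\mu:=1/(2^{r+2}t)$. Choose constants
\[1/n\ll\eta\ll p\ll\eps_1\ll\eps_2\ll\gamma,\,1/s,\,1/q.\]
By (D), for every $r$-set $e$, at least half of the $r$-graphs $G[e\cup Y]$ contain a $G$-octahedron on $e$. If $e\in G$, then at least half of them also contain a clique through $e$, since $me$ is divisible. By double counting, there is $\gamma_0=\gamma_0(s)>0$ such that $G$ is $\gamma_0$-rich and the gadget $K_q^r-e$ is $\gamma_0$-abundant for every $e\in G$.

\emph{Step 1: Reserves.} Let $X$ be a $p$-random subgraph of $G$. By (A2) we may assume that $\Delta(X)\le2pn$ and that, for every $e\in G$, the gadget $K_q^r-e$ is $\gamma_1$-abundant in $X$, where $\gamma_1=\gamma_0p^{\binom qr}/2$.

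\emph{Step 2: The omni-absorber.} Take $A_0$ and $\mc F$ from Theorem~\ref{thm:omni}. Apply Lemma~\ref{lem:embed} with $J=X\cup A_0$ to embed edge-disjoint fake edges $F_e\subseteq G\setminus X$, one for each $e\in A_0$, whose union has maximum codegree at most $\eps_1n$. For $e\in X$ put $F_e:=\{e\}$. For $Q\in\mc F$, let $L_Q$ be the union of $F_e$ over the $r$-subsets $e$ of $Q$. This is a divisible subgraph of $G$ with at most $t$ edges.

Let $J'$ be the union of all the $F_e$. Then $\Delta(J')\le2\eps_1n$, and each edge of $J'$ lies in boundedly many $L_Q$. By Theorem~\ref{thm:abs} and Lemma~\ref{lem:embed}, there are edge-disjoint absorbers $A_Q\subseteq G\setminus J'$ for the $L_Q$, whose union has maximum codegree at most $\eps_2n$. Put
\[A:=\bigcup_{e\in A_0}F_e\ \cup\ \bigcup_{Q\in\mc F}A_Q.\]
If $L\subseteq X$ is divisible, then some $\mc Q\subseteq\mc F$ decomposes $L\cup A_0$. So $L\cup A$ is the edge-disjoint union of the $r$-graphs $L_Q\cup A_Q$ for $Q\in\mc Q$ and $A_Q$ for $Q\in\mc F\setminus\mc Q$. Hence $L\cup A$ has a decomposition. In particular, $A$ is divisible.

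\emph{Step 3: The nibble.} Let $G':=G\setminus(A\cup X)$. By (S), it has a fractional decomposition $w$ with weights at most $n^{r-q}/\gamma$. Sample each clique $Q$ independently with probability $w(Q)\sqrt n$. With high probability, each edge of $G'$ lies in $(1+o(1))\sqrt n$ sampled cliques, and each $(r+1)$-set lies in at most $\log n$ of them. Apply Theorem~\ref{thm:EGJ}, with $\Delta=(1+o(1))\sqrt n$, to the $\binom qr$-graph whose vertices are the edges of $G'$ and whose edges are the sampled cliques. For each $(r-1)$-set of degree at least $\eta n$ in $G'$, take as one of the sets $\mc E$ the sampled cliques containing it. We obtain edge-disjoint cliques of $G'$ whose uncovered subgraph $G''$ has $\Delta(G'')\le\eta n$.

\emph{Step 4: Covering and absorbing.} Apply Lemma~\ref{lem:embed}, with host $X$ and $J=G''$, to extend the edges of $G''$ to edge-disjoint cliques whose other edges lie in $X$. Let $L$ be the unused part of $X$. We have now decomposed $G\setminus(A\cup L)$. Since $G$ and $A$ are divisible, so is $L$, and Step 2 decomposes $A\cup L$.
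\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\emph{Upper bound.} Let $G$ be divisible with $\delta(G)\ge(\max\{\dfr,\dint\}+\eps)n$, and let $s$ be a large constant. Fix $S$ with $|S|\le r$, and let $Y$ be a random $s$-set outside $S$. By Hoeffding's inequality and a union bound over the $(r-1)$-subsets of $S\cup Y$, the probability that $\delta(G[S\cup Y])<(\dint+\eps/2)|S\cup Y|$ is at most $(s+r)^{r-1}e^{-\Omega(\eps^2s)}\le\mu$. So Proposition~\ref{prop:flex} gives (D). Theorem~\ref{thm:low}, applied with $\eps/2$, gives (S) for small enough $\gamma$. By Theorem~\ref{thm:general}, $G$ has a decomposition when $n$ is large.

\emph{Lower bound.} Clearly $\dec\ge\dint$. To see that $\dec\ge\dfr$, let $G$ be a large $r$-graph, not necessarily divisible, with $\delta(G)\ge(\dec+\eps)n$. By Theorem~\ref{thm:int}(i) and \eqref{eq:rich}, it is $\eps^r$-rich. Fix an integer $b\ge6/\eps$ with $b\equiv1\pmod m$, and partition the edges of $G$ at random into $J_1,\dots,J_b$. By (A2) we may assume that each $J_i$ is $\Omega(1)$-rich and has $\Delta(J_i)\le2n/b$.

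For each $i<b$, Lemma~\ref{lem:trim} gives $D_i\subseteq J_i$ with $D_i\equiv J_i-G$ and $\Delta(D_i)\le n/b^2$. Move all the $D_i$ into $J_b$. Now $J_i\equiv G$ for $i<b$, and $J_b\equiv G-(b-1)G\equiv G$. Each $G\setminus J_i$ is therefore divisible, and it has minimum codegree at least $(\dec+\eps/2)n$. So it has a decomposition. The sum of these $b$ decompositions, divided by $b-1$, is a fractional decomposition of $G$.
\end{proof}

\section{Further Directions}

We have not determined any threshold with $r\ge3$ exactly. For simplices of large uniformity, however, the problem is now purely one about lattices, and our bounds on $1-\delta_{K_{r+1}^r}$ differ by a factor of $r/2$. At $r=2$, both bounds in Theorem~\ref{thm:int}(i)--(ii) equal Nash-Williams' constant $3/4$.

\begin{question}
Is $\delta_{K_{r+1}^r}=1-2^{-r}$ for every $r\ge2$?
\end{question}

For tetrahedra our results give $7/8\le\delta_{K_4^3}\le\max\{\delta^*_{K_4^3},11/12\}$. Our proof of Theorem~\ref{thm:sep} needs $r$ to be very large, and we do not know the least uniformity in which the decomposition and fractional thresholds differ. In the opposite regime, Corollary~\ref{cor:main}(iii) stops just short of equality.

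\begin{question}
Is $\dec=\dfr$ whenever $q$ is sufficiently large in terms of $r$?
\end{question}

Finally, it would be interesting to extend Theorem~\ref{thm:main} from cliques to arbitrary $r$-graphs. Our argument uses fake edges on every $r$-set, and these need not be available when the threshold is below $1-2^{1-r}$.

\end{document}
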